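\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\quo}{/\!/}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
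\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pro}{pro}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\PIdeg}{PI.deg}

\begin{document}

\title{Order of magnitude of multiplicities in the branching problem and complexity of nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kitagawa showed that a partial flag variety $G/P$ is $G'$-spherical if a Zariski dense family of modules cohomologically induced from $P$ has uniformly bounded multiplicities on restriction to a reductive subgroup $G'$.
We determine the largest multiplicity and the length of the restriction of \emph{every} irreducible $(\lie g,K)$-module, up to a factor depending only on the groups.
The answer is expressed by the complexities and ranks of a chain of induced nilpotent orbits attached to the annihilator.

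It follows that the multiplicities of a single non-zero cohomologically induced module reach a constant times $\delta^{c}$, where $\delta$ is the distance of the parameter from the walls and $c$ is the complexity of $G/P$.
In the top degree we obtain the exact exponent of growth, and a necessary and sufficient condition for boundedness, for any irreducible inducing module.
\end{abstract}

\section{Introduction}

This paper is about the size of the multiplicities in the restriction of an irreducible representation to a reductive subgroup.
We compute the largest multiplicity up to a bounded factor.
Criteria for boundedness in terms of spherical or coisotropic actions correspond to the vanishing of the exponents in the formula.

Let $G_\RR$ be a connected semisimple Lie group with finite center and Cartan involution $\theta$.
Let $G'_\RR$ be a $\theta$-stable connected reductive subgroup such that $\lie g'$ is algebraic in $\lie g$.
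We write $(\lie g,K)\supset(\lie g',K')$ for the corresponding pairs, $G$ for the adjoint group of $\lie g$, and $G'\subset G$ for the connected reductive subgroup with Lie algebra $\lie g'$.
For a $\lie g$-module $V$, put
\[
\MM(V)=\sup_{V'}\dim\Hom_{\lie g'}(V,V'),
\]
the supremum being over the irreducible $\lie g'$-modules $V'$.
If $V$ is irreducible, the associated variety of $\Ann V$ is the closure of one nilpotent orbit $\OO(V)\subset\lie g^*$ \cite{Jo85}.

The link between small multiplicities and spherical flag varieties goes back to Vinberg--Kimel'fel'd \cite{VK78}.
For infinite-dimensional representations it was developed by Kobayashi--Oshima \cite{KO13}, Kobayashi \cite{Ko22} and Aizenbud--Gourevitch \cite{AG}, among others.
The two results closest to ours are due to Kitagawa.

\begin{fact}[{\cite[Theorem 1.2]{Ki21}}]\label{fact:coiso}
An irreducible $(\lie g,K)$-module $V$ satisfies $\MM(V)<\infty$ if and only if the action of $G'$ on $\OO(V)$ is coisotropic.
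\end{fact}

Let $P\subset G$ be a $\theta$-stable parabolic subgroup, $\lie p=\lie l\oplus\lie u$ a $\theta$-stable Levi decomposition, and $\Rc^j$ the cohomological induction functors on $(\lie l,K_L)$-modules (see Section \ref{sec:coh}).
For a character $\xi$ of $(\lie l,K_L)$ we abbreviate $Z\otimes\CC_\xi$ to $Z_\xi$.

\begin{fact}[{\cite[Theorems 3.18 and 4.10]{Ki25}}]\label{fact:source}
Let $Z$ have finite length, and let $\xi$ run over a Zariski dense set of characters with $\Rc^j(Z_\xi)\neq0$.
If $\MM(\Rc^j(Z_\xi))$ is bounded, then $G/P$ is $G'$-spherical.
If the length of $\Rc^j(Z_\xi)|_{\lie g'}$ is bounded, then $G'$ is transitive on $G/P$.
\end{fact}

Neither fact says how large $\MM(V)$ is.
The orbit $\OO(V)$ cannot decide this, since it is zero for all finite-dimensional $V$.
For such $V$, Akhiezer--Panyushev \cite{AP02} and Timashev \cite{Ti04} showed that the best exponent in a bound by a power of the norm of the highest weight is a complexity.
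To treat all modules and all directions of the parameter, we replace $\OO(V)$ by a chain of orbits.

By Duflo's theorem \cite{Du77}, we can choose $\lambda$ with $\Ann V=\Ann L(\lambda)$, where $L(\lambda)$ is the irreducible module of highest weight $\lambda-\rho$.
For $t\ge1$, let $\lie l_t=\lie l_t(\lambda)$ be the Levi subalgebra whose roots are the roots in the linear span of
\[
\{\alpha:\pair\lambda\alpha\in\ZZ,\ |\pair\lambda\alpha|\le t\}.
\]
Let $L_{\lie l_t}(\lambda)$ be the irreducible $\lie l_t$-module of highest weight $\lambda-\rho_{\lie l_t}$.
Using Lusztig--Spaltenstein induction, set
\begin{equation}\label{eq:Ot}
\OO_t=\Ind_{\lie l_t}^{\lie g}\OO(L_{\lie l_t}(\lambda)).
\end{equation}
These orbits decrease with $t$, change at most $\operatorname{rank}\lie g$ times, and equal $\OO(V)$ for large $t$.
For a nilpotent orbit $\OO$, let $2c(\OO)$ be the corank and $r(\OO)$ the defect of the Hamiltonian action of $G'$ on $\OO$.
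Thus $c(\OO)=0$ means that the action is coisotropic.
For the Richardson orbit of $P$, these numbers are the complexity $c(G/P)$ and the rank $r(G/P)$ of the $G'$-variety $G/P$.
Our main result is as follows.

\begin{theorem}\label{thm:main}
There is a constant $C\ge1$, depending only on $(G_\RR,G'_\RR)$, such that every irreducible $(\lie g,K)$-module $V$ satisfies
\[
C^{-1}\exp\int_1^\infty c(\OO_t)\frac{dt}{t}\ \le\ \MM(V)\ \le\ C\exp\int_1^\infty c(\OO_t)\frac{dt}{t}.
\]
The same inequalities hold for the length $\Len(V|_{\lie g'})$, with $c+r$ in place of $c$.
\end{theorem}

Infinite values are allowed, any choice of $\lambda$ may be used, and the infinitesimal character need not be regular or integral.
Fact \ref{fact:coiso} corresponds to the convergence of the integral.
By \cite[Theorem 3.9]{Ki25}, the estimate for $\MM(V)$ also holds for the essential supremum of the multiplicities in the restriction of an irreducible unitary representation.

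For example, let $V$ be finite dimensional with highest weight $\sum b_j\varpi_j$, numbered so that $b_1\ge b_2\ge\cdots$.
Let $X_j$ be the flag variety attached to $\varpi_1+\dots+\varpi_j$, with $X_0$ a point.
Then $\MM(V)$ agrees, up to a bounded factor, with
\[
\prod_j(1+b_j)^{c(X_j)-c(X_{j-1})}.
\]
For a Cartan subalgebra of $\lie{sl}_3$, this product is the familiar value $1+\min(b_1,b_2)$.

We return to cohomological induction.
Let $Z$ be an irreducible $(\lie l,K_L)$-module and $\lambda_\xi$ the parameter of the infinitesimal character of $\Rc^j(Z_\xi)$ specified in Section \ref{sec:coh}.
Put
\[
\delta(\xi)=\max\bigl(1,\ \min\{|\pair{\lambda_\xi}\alpha|:\alpha\text{ a root of }\lie u,\ \pair{\lambda_\xi}\alpha\in\ZZ\}\bigr),
\]
with the conventions $\min\emptyset=\infty$ and $\infty^0=1$.

\begin{theorem}\label{thm:coh}
Set $\OO=\Ind_{\lie l}^{\lie g}\OO(Z)$ and $s=\dim(\lie u\cap\lie k)$.
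Let $V$ be an irreducible subquotient of $\Rc^j(Z_\xi)$.
\begin{enumerate}
\item One has $\MM(V)\ge C^{-1}\delta(\xi)^{c(G/P)}$.
\item If $j=s$ and $V$ is a quotient, then $\MM(V)\ge C^{-1}\delta(\xi)^{c(\OO)}$.
\item If $\MM(V)<\infty$ or $c(\OO)=0$, then $\MM(V)\le C_Z(1+|\xi|)^{c(\OO)}$.
\end{enumerate}
Here $C$ depends only on the groups, and $C_Z$ only on the groups and $Z$.
All three assertions remain true with $\Len(V|_{\lie g'})$ and $c+r$ in place of $\MM(V)$ and $c$.
\end{theorem}

By the first assertion, one module with $\MM(V)<\delta(\xi)/C$ already forces $G/P$ to be spherical.
This contains Fact \ref{fact:source}.
The other two show that, in the top degree and far from the walls, boundedness is \emph{equivalent} to $c(\OO)=0$ (Corollary \ref{cor:coh}).
We do not compute the constants, so our results do not decide multiplicity-freeness.

The proof compares multiplicities with Hilbert functions of $\UU(\lie g)/\Ann V$.
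Section \ref{sec:orbit} contains a dimension estimate for nilpotent orbits.
In Section \ref{sec:prim} we show that, in degrees near $t$, a primitive quotient grows like the coordinate ring of $\overline{\OO_t}$.
Sections \ref{sec:mult} and \ref{sec:coh} prove the two theorems.

Several ideas are borrowed.
The reduction to highest weight modules through the PI degree is Kitagawa's \cite{Ki21,Ki23,Ki25}.
Comparing a weight with a Zariski dense set of its translates is a method of Jantzen \cite{Ja79}, and primitive ideals of $\lie g$ were related to those of Levi subalgebras by Barbasch--Vogan \cite{BV83}.
The counting in Section \ref{sec:mult} refines the usual proof of Joseph's theorem that $\UU(\lie g)/\Ann L(\lambda)$ has twice the Gelfand--Kirillov dimension of $L(\lambda)$ (see \cite{Ja83}).

\subsection*{Notation and convention}

The letters $C,C'$ denote positive constants depending only on the groups; their values may change from line to line.
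We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$.
Outside integrals, $t$ and $k$ are positive integers.

Fix maximal tori $T'\subset T$ of $G'$ and $G$, and a cocharacter of $T'$ with the same centralizer in $G$ as $T'$.
It defines a decomposition $\lie g=\lie g_{<0}\oplus\lie g_0\oplus\lie g_{>0}$.
We fix a Borel subgroup $B\supset T$ with $\lie g_{>0}\subset\lie b$.
Then $B'=B\cap G'$ is a Borel subgroup of $G'$.
The nilradicals are $\lie n$ and $\lie n'\subset\lie g_{>0}$, with opposites $\bar{\lie n}$ and $\bar{\lie n}'$.
The Verma module with quotient $L(\lambda)$ is $M(\lambda)$, and $I(\lambda)=\Ann L(\lambda)$.

We put $\UU=\UU(\lie g)$, with standard filtration $\UU_k$, and $S=S(\lie g)$.
The nilpotent cone is $\NN\subset\lie g^*$.
We write $\II(X)\subset S$ for the ideal of a subset $X\subset\lie g^*$, and $\VV(J)$ for the zero set of $\gr J$ when $J$ is an ideal of $\UU$.
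The height of a weight is $\hgt\eta=\pair\eta\rho$, and the height of an irreducible $G$-module is that of its highest weight.
For a rational $G$-module $E$, the sum of the irreducible submodules of height at most $k$ is denoted by $E^{[k]}$.

\section{Nilpotent orbits}\label{sec:orbit}

The aim of this section is to bound the dimension of the part of a nilpotent orbit that vanishes on $\lie b'$ or on $\lie n'$.

\subsection{Complexity and rank}

Let $\OO\subset\NN$ be an orbit, with Kirillov--Kostant form $\omega$.
Let $d(\OO)=\dim\overline\OO\quo G'$, and let $r(\OO)$ be the dimension of the image of $\overline\OO$ in $(\lie g')^*\quo G'$.
Let $2c(\OO)$ be the largest rank of a matrix $(\{f_i,f_j\}(x))$ with $f_i\in S^{G'}$ and $x\in\overline\OO$.
These three functions are visibly monotone for the closure order.

\begin{fact}\label{fact:ham}
\begin{enumerate}
\item The field $\CC(\OO)^{G'}$ has transcendence degree $d(\OO)$.
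Consequently $2c(\OO)$ is the corank of the action, $r(\OO)$ is its defect, and $d=2c+r$.
\item If $\OO$ is the Richardson orbit of $P$, then $c(\OO)=c(G/P)$ and $r(\OO)=r(G/P)$.
\end{enumerate}
\end{fact}

The first sentence is Losev's theorem \cite[Theorem 1.2.9 of the arXiv version]{Lo09a} for the normalization of $\overline\OO$.
For the corank and the defect, see \cite[Section 2.1]{Lo09b}.
The second assertion is Knop's computation for cotangent bundles \cite[Satz 7.1]{Kn90}, since $T^*(G/P)\to\overline\OO$ is generically finite.

\subsection{Annihilator of a Borel subalgebra}

Let $\mathbb F\supset\CC$ be an algebraically closed field of finite transcendence degree.
A point $x\in\NN(\mathbb F)$ is a morphism from a smooth irreducible variety to a nilpotent orbit, where the variety may be shrunk or replaced by an \'etale cover.
Let $\omega_x\in\Omega^2_{\mathbb F/\CC}$ be the pull-back of the Kirillov--Kostant form of that orbit.
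Let $\pi\colon\lie g^*\to\lie g^*\quo G'$ be the quotient map.

\begin{lemma}\label{lem:form}
If $x_1,x_2\in(\NN\cap\lie b'^\perp)(\mathbb F)$ and $\pi(x_1)=\pi(x_2)$, then $\omega_{x_1}=\omega_{x_2}$.
\end{lemma}

\begin{proof}
We first describe two operations which do not change $\omega_x$.

(a) \emph{If $x\in(\NN\cap\lie b'^\perp)(\mathbb F)$ and $b\in B'(\mathbb F)$, then $\omega_{bx}=\omega_x$.}
A nilpotent element vanishes on its stabilizer in $\lie g$.
Hence $\vartheta(\ad^*(\zeta)x)=\langle x,\zeta\rangle$ defines an invariant $1$-form on its orbit, and $d\vartheta=\pm\omega$.
The pull-backs of $\vartheta$ by $bx$ and by $x$ differ by $\langle x,b^{-1}db\rangle=0$.

(b) \emph{If $\gamma$ is a cocharacter of $T'$ and $x'=\lim_{z\to0}\gamma(z)x$ exists, then $\omega_{x'}=\omega_x$.}
Consider the Springer map $T^*(G/B)\to\NN$.
For every lift $\tilde x$ of $x$, the pull-back of the canonical symplectic form by $\tilde x$ is $\omega_x$.
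Indeed, write $x=gx_0$ with $g\in G(\mathbb F)$ and $x_0\in\NN(\CC)$.
The claim holds for the lift $g\tilde x_0$, with $\tilde x_0$ constant, by the moment map property.
Any two lifts give the same form, because all subvarieties of the Steinberg variety are isotropic \cite[Sections 1.3 and 3.3]{CG97}.
Now the Springer map is proper, so $\gamma(z)\tilde x$ extends to $z=0$, where it lifts $x'$.
The pulled-back form is constant for $z\ne0$, hence also at $z=0$.

By the Hilbert--Mumford--Birkes theorem over $\mathbb F$, some cocharacter $\gamma_i$ of $G'$ takes $x_i$ in the limit to the closed orbit in the fiber of $\pi$.
This persists when $\gamma_i$ is conjugated by an element of its parabolic subgroup.
That subgroup shares a maximal torus with $B'$, so we may assume that $\gamma_i$ is $B'(\mathbb F)$-conjugate to a cocharacter of $T'$.
By (a) and (b), we may therefore assume that $x_1$ and $x_2$ lie in the same $G'(\mathbb F)$-orbit.
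The Bruhat decomposition gives $b_2x_2=\dot wb_1x_1$ with $b_i\in B'(\mathbb F)$ and $\dot w\in G'(\CC)$.
Since $\dot w$ is constant, (a) finishes the proof.
\end{proof}

\begin{proposition}\label{prop:dim}
Every nilpotent orbit $\OO$ satisfies
\begin{align*}
\dim(\overline\OO\cap\lie b'^\perp)&\le\tfrac12\dim\OO+c(\OO),\\
\dim(\overline\OO\cap\lie n'^\perp)&\le\tfrac12\dim\OO+c(\OO)+r(\OO).
\end{align*}
\end{proposition}

\begin{proof}
By monotonicity, for the first inequality it suffices to treat an irreducible component $Y$ of $\OO\cap\lie b'^\perp$.
Shrink $Y$ so that it is smooth and $\pi|_Y$ is smooth onto its image.
Apply Lemma \ref{lem:form} to the two projections of the component of $Y\times_{\pi(Y)}Y$ containing the diagonal.
Evaluating on tangent vectors $(v,0)$ and $(v',v')$ at $(y,y)$, we find that $\ker(d\pi|_{T_yY})$ lies in the radical of $\omega|_{T_yY}$.

The Hamiltonian vector fields of elements of $S^{G'}$ kill the functions in $\lie b'$, so they are tangent to $Y$.
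Let $E\subset T_yY$ be the space of their values.
The orthogonal of $E$ in $T_yY$ is $\ker(d\pi|_{T_yY})$.
Hence $E$ maps onto the quotient of $T_yY$ by its radical, and
\[
\operatorname{rank}\omega|_{T_yY}=\operatorname{rank}\omega|_E\le2c(\OO).
\]
The radical has dimension at most $\dim\OO-\dim Y$, which gives the first inequality.

Each component of $\overline\OO\cap\lie n'^\perp$ is a cone, and so it meets the zero fiber $\overline\OO\cap\lie b'^\perp$ of the restriction map to $(\lie t')^*$.
An element of $\lie n'^\perp$ and its restriction to $\lie t'$ define the same point of $(\lie g')^*\quo G'$.
Thus the image of this map has dimension at most $r(\OO)$, and the second inequality follows from the first.
\end{proof}

\begin{remark}
Proposition \ref{prop:dim} is in the spirit of Losev's equidimensionality theorems \cite{Lo09a,Lo09b}.
For $c(\OO)=0$, it shows that Kitagawa's condition implies the $\overline\OO$-sphericity of $G/B'$ in the sense of \cite{AG}.
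\end{remark}

\section{Growth of primitive quotients}\label{sec:prim}

Here we estimate Hilbert functions attached to $\UU/I(\lambda)$ from above and below.
The point is that the constants do not depend on $\lambda$.

\subsection{Induced ideals}

The first lemma is well known; we include the short argument.

\begin{lemma}\label{lem:ind}
Let $\lie p=\lie l\oplus\lie u$ be any parabolic subalgebra, $Z$ an irreducible $\lie l$-module, and $\OO=\Ind_{\lie l}^{\lie g}\OO(Z)$.
For a character $\xi$ of $\lie l$, let $J_\xi$ be the largest two-sided ideal in $\UU(\lie u+\Ann Z_\xi)$, that is, the annihilator of $\UU\otimes_{\UU(\lie p)}Z_\xi$.
Then $\VV(J_\xi)=\overline\OO$.
Moreover, there is $n$ such that $\II(\OO)^n\subset\gr I$ for all primitive ideals $I\supset\bigcap_\xi J_\xi$.
The same holds if $J_\xi$ is the largest two-sided ideal in the right ideal $(\lie u+\Ann Z_\xi)\UU$.
\end{lemma}

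\begin{proof}
Identify $\lie g^*$ with $\lie g$.
For an ideal $J$ of $\UU(\lie l)$, let $M$ be the quotient of $\UU$ by the left ideal generated by $\lie u+J$.
The support of $\gr M$ is $\VV(J)+\lie u$, so $\VV(\Ann M)\supset G(\VV(J)+\lie u)$.
Conversely, $u\mapsto(g\mapsto\Ad(g)^{-1}u)$ embeds $\UU/\Ann M$ in the filtered $\UU$-module $(\CC[G]\otimes M)^P$.
The associated graded module of the latter embeds in the space of functions on $G\times_P\operatorname{Spec}\gr M$, a scheme proper over $\lie g$.
It is thus finitely generated over $S$ and supported on $G(\VV(J)+\lie u)$.
So equality holds.

Taking $J=\Ann Z_\xi$ gives the first claim.
Next let $J$ be generated by the annihilator of $Z$ in $\UU([\lie l,\lie l])$.
Then $\Ann M\subset\bigcap J_\xi$, and $\VV(J)=\overline{\OO(Z)}+\lie z$, where $\lie z$ is the center of $\lie l$.
Hence $\VV(\Ann M)\cap\NN=\overline\OO$.
Since $\gr I\supset\II(\NN)$, the second claim follows from the Nullstellensatz.
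The case of right ideals is symmetric.
\end{proof}

We use the following semicontinuity statement.

\begin{fact}[{\cite[Proposition 2.3]{Ki25}}]\label{fact:lsc}
For a subspace $E\subset\UU$, the dimension of the image of $E$ in $\UU/I(\mu)$ is a Zariski lower semicontinuous function of $\mu\in\lie t^*$.
\end{fact}

\begin{lemma}\label{lem:family}
Let $\lie l\supset\lie t$ be a Levi subalgebra, not necessarily standard, and $\OO=\Ind_{\lie l}^{\lie g}\OO(L_{\lie l}(\lambda))$.
Let $\Pi\subset\lie t^*$ be the affine space of weights agreeing with $\lambda$ on the coroots of $\lie l$.
\begin{enumerate}
\item If all integral roots of $\mu\in\Pi$ belong to $\lie l$, then $\OO(L(\mu))=\OO$.
\item There is $n$ such that $\II(\OO)^n\subset\gr I(\mu)$ for all $\mu\in\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a Weyl group element $x$ which makes $\lie l$ standard and keeps its positive roots positive.
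Let $\mu$ be as in 1.
No inversion of $x$ is integral for $\mu$.
A reflection in a non-integral simple root does not change the primitive ideal (\cite{Du77}, \cite[Kapitel 5]{Ja83}), so $I(\mu)=I(x\mu)$.
By the linkage principle, $L(x\mu)$ is parabolically induced from a twist of $L_{x\lie l}(x\lambda)$ by a character.
Lemma \ref{lem:ind} now gives 1, and shows that these $I(\mu)$ contain the ideal $\bigcap J_\xi$.
Such $\mu$ are dense in $\Pi$.
By Fact \ref{fact:lsc}, the inclusion holds for all $\mu\in\Pi$, which gives 2.
\end{proof}

From now on we fix $\lambda$, put $I=I(\lambda)$, and define $\OO_t$ by \eqref{eq:Ot}.
Let $\Pi_t$ be the affine space of Lemma \ref{lem:family} for $\lie l_t$.
For $k\ge t$ we have $\Pi_k\subset\Pi_t$, so the lemma gives $\OO_k\subset\overline{\OO_t}$.
It also gives $\OO_t=\OO(L(\lambda))$ once $\lie l_t$ contains all integral roots.
There are integers $1=t_0<t_1<\dots<t_p$, with $p\le\operatorname{rank}\lie g$, such that $\OO_t$ is constant on each $[t_i,t_{i+1})$, where $t_{p+1}=\infty$.
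For a non-negative function $f$ on the set of nilpotent orbits, put
\[
E_f(k)=\exp\int_1^kf(\OO_t)\frac{dt}t .
\]
For each of the finitely many $f$ used below, $E_f(Ck)\asymp E_f(k)$.

\subsection{Translation}

Let $R$ be the system of integral roots of $\lambda$, with Weyl group $W_R$ and simple roots $\beta_i$.
Write $\lambda=w\Lambda$ with $w\in W_R$ and $a_i=\pair\Lambda{\beta_i}\ge0$ for all $i$.
Expanding positive coroots in the $\beta_i^\vee$, we see that the roots of $\lie l_t$ are those in the span of $\{w\beta_i:a_i\le t\}$.
Let $W_t$ be generated by the reflections $s_i$ in the $\beta_i$ with $a_i\le t$.
For a reduced word $y=s_{i_1}\cdots s_{i_l}$ we have $\Lambda-y\Lambda=\sum_qa_{i_q}s_{i_1}\cdots s_{i_{q-1}}\beta_{i_q}$, and the roots in this sum are positive.
Therefore
\begin{equation}\label{eq:far}
\hgt(\Lambda-y\Lambda)>t\qquad(y\in W_R\setminus W_t).
\end{equation}

Call an element $\nu$ of the root lattice \emph{admissible} if $\pair{\Lambda+\nu}{\beta_i}$ is zero when $a_i=0$ and positive otherwise.
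For such $\nu$ put
\[
I_\nu=I(\lambda+w\nu),\qquad N_\nu=M(\Lambda+\nu)/I_\nu M(\Lambda+\nu).
\]
Let $F_\nu$ be the irreducible $G$-module with extremal weight $-\nu$.
Let $T_\nu$ be the functor of tensoring with $F_\nu$ and projecting to the generalized infinitesimal character $\Lambda$.

\begin{fact}\label{fact:O}
\begin{enumerate}
\item \textup{(\cite{BG80,Jo79})} The natural map from $\UU/I_\nu$ to the space of $\ad\lie g$-finite linear maps $M(\Lambda+\nu)\to N_\nu$ is bijective.
In particular, $\UU/I_\nu$ is the algebra of $\ad\lie g$-finite endomorphisms of $N_\nu$.
\item \textup{(\cite{Ja79}, \cite[Chapter 7]{Hu08})} $T_\nu$ is an equivalence between the blocks of $\Lambda+\nu$ and $\Lambda$ in the category $\mathcal O$.
For $y\in W_R$ it takes $M(y(\Lambda+\nu))$ to $M(y\Lambda)$ and $L(y(\Lambda+\nu))$ to $L(y\Lambda)$.
\item \textup{(\cite{Kos63})} For every primitive ideal $J$, the space $(\UU/J)^{[k]}$ lies in the image of $\UU_k$.
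\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:transl}
If $\nu$ is admissible, then $T_\nu N_\nu\simeq N_0$ and $(\gr I_\nu)^{2\hgt F_\nu+1}\subset\gr I$.
\end{lemma}

\begin{proof}
Put $F=F_\nu$, and let $\Delta\colon\UU\to\UU\otimes\End F$ be the diagonal map.
For a module $X$ in the block of $\Lambda+\nu$ we have $\Ann(X\otimes F)=\Delta^{-1}(\Ann X\otimes\End F)$, and the projection onto $T_\nu X$ is given by a central idempotent of $\UU/\Ann(X\otimes F)$.
So $\Ann T_\nu X$ depends only on $\Ann X$.
Hence $T_\nu N_\nu$ is a quotient of $M(\Lambda)$ with annihilator $I$, and thus a quotient of $N_0$.
The same argument for the inverse equivalence shows that the lengths are equal.
This proves the first claim.

Thus $N_0$ is a direct summand of $N_\nu\otimes F$.
Restricting an operator to this summand and projecting back, we obtain by Fact \ref{fact:O} a $G$-equivariant linear map
\[
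\kappa\colon\UU\otimes\End F\to\UU/I .
\]
It satisfies $\kappa(1)=1$, $\kappa(\Delta(u)y)=u\kappa(y)$ and $\kappa(I_\nu\otimes\End F)=0$.
Induction on $j$ gives $\UU_j\otimes\End F=\Delta(\UU_j)(1\otimes\End F)$.
The constituents of $\End F$ have height at most $2\hgt F$.
By Fact \ref{fact:O} again, $\kappa(\UU_j\otimes\End F)$ lies in the image of $\UU_{j+2\hgt F}$.

Let $n=2\hgt F+1$, let $u_1,\dots,u_n\in I_\nu$ have degrees $e_1,\dots,e_n$, and put $e=\sum e_i$.
Since $\Delta(u_i)\in(I_\nu+\UU_{e_i-1})\otimes\End F$, we have
\[
\Delta(u_1\cdots u_n)\in(I_\nu+\UU_{e-n})\otimes\End F .
\]
Applying $\kappa$ gives $u_1\cdots u_n\in I+\UU_{e-1}$.
So the product of the symbols lies in $\gr I$.
\end{proof}

\begin{proposition}\label{prop:nilp}
There is an integer $C$ such that $\II(\OO_t)^{Ct}\subset\gr I$ for all $\lambda$ and $t$.
\end{proposition}

\begin{proof}
Let $\omega_i$ be the fundamental weights of $R$, taken in the span of $R$.
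Choose $q\ge1$, the same for all $R$, such that the $q\omega_i$ lie in the root lattice.
Put $a_i'=0$ if $a_i=0$, and otherwise let $a'_i\in\{1,\dots,q\}$ be congruent to $a_i$ modulo $q$.
Then $\nu=\sum_{a_i\le t}(a_i'-a_i)\omega_i$ is admissible, and $\hgt F_\nu\lesssim t$.

The $\lie l_t$-modules $L_{\lie l_t}(\lambda)$ and $L_{\lie l_t}(\lambda+w\nu)$ are translates of each other, so they have the same nilpotent orbit.
The affine space $\Pi_t+w\nu$ is determined by the roots $w\beta_i$ and the numbers $a_i'$ with $a_i\le t$.
It therefore belongs to a finite list independent of $\lambda$ and $t$.
By Lemma \ref{lem:family}, $\II(\OO_t)^{C}\subset\gr I_\nu$.
Now apply Lemma \ref{lem:transl}.
\end{proof}

\begin{proposition}\label{prop:deform}
For every $t$ there is a primitive ideal $I'$ such that $\VV(I')=\overline{\OO_t}$ and $(\UU/I')^{[t]}\simeq(\UU/I)^{[t]}$ as $G$-modules.
\end{proposition}

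\begin{proof}
Let $\Gamma$ consist of the $\nu$ in the root lattice with $\pair\nu{\beta_i}=0$ for $a_i\le t$ and $\pair\nu{\beta_i}\ge0$ for all $i$.
These elements are admissible.
As the $\beta_i$ are linearly independent, $\lambda+w\Gamma$ is Zariski dense in $\Pi_t$.

By Lemma \ref{lem:transl}, we can write $\ch N_\nu=\sum_{y\in W_R}c_y\ch M(y(\Lambda+\nu))$ with $c_y$ independent of $\nu\in\Gamma$.
Let $F$ be an irreducible $G$-module.
By Fact \ref{fact:O} and the projectivity of $M(\Lambda+\nu)$, the multiplicity of $F$ in $\UU/I_\nu$ is
\[
[F^*\otimes N_\nu:L(\Lambda+\nu)]=\sum_yc_y\dim F_{y(\Lambda+\nu)-(\Lambda+\nu)},
\]
where the subscript denotes a weight space.
Suppose $\hgt F\le t$.
By \eqref{eq:far} for $\Lambda+\nu$, only elements $y\in W_t$ contribute, and these fix $\nu$.
So the multiplicity is independent of $\nu$.

By Fact \ref{fact:lsc}, applied to isotypic components, it follows that $(\UU/I(\mu))^{[t]}\simeq(\UU/I)^{[t]}$ for $\mu$ in a dense open subset of $\Pi_t$.
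In this subset choose $\mu$ with no integral root outside $\lie l_t$, and take $I'=I(\mu)$.
\end{proof}

\subsection{Upper bound}

For a homogeneous ideal $\lie a\subset S$, put $H_{\lie a}(k)=\dim(S/\lie a)_{\le k}$.

\begin{lemma}\label{lem:upper}
Let $X\subset\lie g^*$ be a closed cone and $n\ge1$.
There is a constant $C_{X,n}$ such that, whenever $\II(X)^{nt}\subset\lie a$ and $k\ge t$,
\[
H_{\lie a}(k)\le C_{X,n}(k/t)^{\dim X}H_{\lie a}(t).
\]
\end{lemma}

\begin{proof}
Choose a basis $x_1,\dots,x_D,y_1,\dots,y_l$ of $\lie g$, with $D=\dim X$, such that the $x_i$ have no common zero on $X\setminus\{0\}$.
For some $e$, the ideal $\II(X)+(x_1,\dots,x_D)$ contains all forms of degree $e$.
Then $S/\lie a$ is generated over $\CC[x_1,\dots,x_D]$ in degrees below $ent$.
So $(S/\lie a)_{\le k}$ is spanned by monomials whose $x$-exponents are at most $k$ and whose $y$-exponents are at most $ent$.

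Put $q=\lfloor t/\dim\lie g\rfloor+1$.
Each of these monomials is the product of a monomial of degree at most $t$ and one whose exponents are divisible by $q$.
There are at most $(k/q+1)^D(ent/q+1)^l$ possibilities for the second factor.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $\lie h$ be $0$, $\lie n'$ or $\lie b'$, and put $f(\OO)=\dim(\overline\OO\cap\lie h^\perp)$.
Then $H_{\gr I+\lie hS}(k)\lesssim E_f(k)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:nilp}, the ideal $\gr I+\lie hS$ contains $\II(\overline{\OO_t}\cap\lie h^\perp)^{Ct}$ for all $t$.
The points $t_i$ cut $[1,k]$ into a bounded number of intervals.
Apply Lemma \ref{lem:upper} to each of them.
\end{proof}

\subsection{Lower bound}

The next lemma is a form of the familiar passage to a filtration whose associated graded module is pure, which goes back to Gabber and Kashiwara.

\begin{lemma}\label{lem:pure}
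Let $J$ be a primitive ideal with $\VV(J)=\overline\OO$.
As a $G$-module, $\UU/J$ is isomorphic to a torsion-free $G$-equivariant $\CC[\overline\OO]$-module.
\end{lemma}

\begin{proof}
Let $\mathcal B=\UU/J$, with standard filtration $\mathcal B_j$.
Regard $\widetilde{\mathcal B}=\bigoplus\mathcal B_j\hbar^j\subset\mathcal B[\hbar^{\pm1}]$ as graded left modules over the Rees algebra $\bigoplus\UU_j\hbar^j$.
Call a finitely generated graded module \emph{small} if its Gelfand--Kirillov dimension is less than $\dim\OO$.
Let $\mathcal B'/\widetilde{\mathcal B}$ be the sum of the small submodules of $\mathcal B[\hbar^{\pm1}]/\widetilde{\mathcal B}$.
Then $\mathcal B'=\bigoplus_{j\in\ZZ}\Phi_j\hbar^j$ for an exhaustive $G$-stable filtration $\Phi$ of the $\UU$-module $\mathcal B$.
Small modules are closed under submodules, quotients and extensions.
Hence $N=\gr^\Phi\mathcal B\simeq\hbar^{-1}\mathcal B'/\mathcal B'$ has no non-zero small submodule.

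The intersection $J'=\bigcap\Phi_j$ is a $G$-stable left ideal, hence a two-sided ideal of $\mathcal B$.
The image of $\bigoplus(J'\cap\mathcal B_j)\hbar^{j-1}$ in $\mathcal B'/\widetilde{\mathcal B}$ is $\gr J'$, which is therefore small.
If $J'\ne0$, then $\gr(\mathcal B/J')$ is small as well, because $\mathcal B$ is prime and noetherian \cite{BK76}.
This is impossible, so $J'=0$.
The isotypic components of $\mathcal B$ are finite dimensional, and so $N\simeq\mathcal B$ as $G$-modules.

Let $N^i\subset N$ be the submodule killed by $\II(\OO)^i$.
Then $N^i=N$ for large $i$.
If $x\in N^i$ and $fx\in N^{i-1}$ with $f\notin\II(\OO)$, then $\II(\OO)^{i-1}x$ has support of dimension less than $\dim\OO$, so it vanishes.
Thus $\bigoplus_iN^i/N^{i-1}$ is the required module.
\end{proof}

Let $H$ be $G'$ or the trivial group, and put $d_H(\OO)=\dim\overline\OO\quo H$.
In the next proof we restrict sections to a subvariety transversal to the orbits, as is done for line bundles in \cite{Ti04}.

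\begin{lemma}\label{lem:lower}
Let $Q$ be a torsion-free $G$-equivariant $\CC[\overline\OO]$-module with finite-dimensional isotypic components, and put $q(k)=\dim(Q^{[k]})^H$.
Then $q(k)\gtrsim(k/t)^{d_H(\OO)}q(t)$ for $k\ge t$, with a constant independent of $Q$.
\end{lemma}

\begin{proof}
We may assume $k\ge2t$.
Put $D=d_H(\OO)$ and $E=(Q^{[t]})^H$.
Let $e_1,\dots,e_l\in E$ be a maximal family linearly independent over $\CC(\OO)$.
Fix $D$ algebraically independent elements of $\CC[\overline\OO]^H$.
Multiplying the $e_i$ by the monomials of degree at most $k/C$ in these elements gives $q(k)\gtrsim lk^D$.
It remains to show that $\dim E\lesssim lt^D$.

The submodule generated by $Q^{[t]}$ embeds in the space of sections of an equivariant vector bundle $\mathcal Q$ on $\OO$.
Fix $x\in\OO$.
By Fact \ref{fact:ham} and Rosenlicht's theorem, there is an irreducible closed subvariety $Y\subset G$ of dimension $D$, independent of $Q$, such that $HYx$ is dense in $\OO$.
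For $e\in E$ define $\phi_e\colon Y\to\mathcal Q_x$ by $\phi_e(g)=g^{-1}e(gx)$.
The map $e\mapsto\phi_e$ is injective, and the $\phi_e$ span a space of dimension at most $l$ over $\CC(Y)$.
Hence some $l$ of the coordinates on $\mathcal Q_x$ suffice to determine $\phi_e$.

Each coordinate of $\phi_e$ is the restriction of a matrix coefficient of $Q^{[t]}$.
It is thus a polynomial of degree at most $t$ in the matrix coefficients attached to a fixed finite set of generators of the monoid of dominant weights of $G$.
The restrictions of such polynomials to $Y$ form a space of dimension $\lesssim t^D$.
\end{proof}

\begin{proposition}\label{prop:lower}
Put $h_H(k)=\dim((\UU/I)^{[k]})^H$.
Then $h_H(k)\gtrsim E_{d_H}(k)$.
\end{proposition}

\begin{proof}
Apply Lemmas \ref{lem:pure} and \ref{lem:lower} to the ideal given by Proposition \ref{prop:deform} for the integer $k$.
We obtain
\[
h_H(k)\gtrsim(k/t)^{d_H(\OO_k)}h_H(t)\qquad(t\le k).
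\]
Use this on the intervals $[t_i,t_{i+1}-1]\cap[1,k]$.
Since $h_H$ is non-decreasing and $h_H(1)\ge1$, the result follows.
\end{proof}

Together with Proposition \ref{prop:nilp}, the next corollary describes $\OO_t$ in terms of $I$ alone, up to a bounded rescaling of $t$.

\begin{corollary}\label{cor:recog}
If $\OO$ is a nilpotent orbit and $\II(\OO)^n\subset\gr I$, then $\OO_k\subset\overline\OO$ for all $k\ge Cn$.
\end{corollary}

\begin{proof}
Suppose that $k\ge n$ and $\OO_k\not\subset\overline\OO$.
For $n\le t\le k$, the cone $X_t=\overline{\OO_t}\cap\overline\OO$ has dimension less than $\dim\OO_t$, and $\II(X_t)^{Ct}\subset\gr I$.
Use Proposition \ref{prop:upper} on $[1,n]$ and Lemma \ref{lem:upper} on the pieces of $[n,k]$.
This gives $H_{\gr I}(k)\lesssim(n/k)E_{\dim}(k)$.
On the other hand, $H_{\gr I}(k)\ge h_{\{1\}}(k)\gtrsim E_{\dim}(k)$ by Fact \ref{fact:O} and Proposition \ref{prop:lower}.
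Hence $k\lesssim n$.
\end{proof}

\section{Multiplicities and lengths}\label{sec:mult}

We now prove Theorem \ref{thm:main}.
Let $V$ be an irreducible $(\lie g,K)$-module with annihilator $I=I(\lambda)$, and put $L=L(\lambda)$ and $\mathcal A=(\UU/I)^{G'}$.

\subsection{Reduction to highest weight vectors}

We need the following results of Kitagawa.
They rest on \cite{Ki21,Ki23}, and are found in \cite[Proposition 3.2, Theorems 3.7 and 3.9, Lemma 4.2, and the proofs of Theorem 3.12 and Lemma 4.2]{Ki25}.

\begin{fact}\label{fact:PI}
Let $X$ be $V$ or $L$.
\begin{enumerate}
\item One has $\PIdeg\mathcal A\le\MM(X)\le C\PIdeg\mathcal A$, and irreducible $\mathcal A$-modules have dimension at most $\PIdeg\mathcal A$.
\item $X|_{\lie g'}$ has finite length if and only if $\dim\mathcal A<\infty$.
\item Suppose that $X=L$ or $\dim\mathcal A<\infty$.
Then $X$ is the direct sum of its primary components $X_\chi$ for the center of $\UU(\lie g')$.
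Each $X_\chi$ has length at most $C$ over $\UU(\lie g')\otimes\mathcal A$, and its composition factors are outer tensor products of irreducible modules.
\end{enumerate}
\end{fact}

Let $n=\dim L^{\lie n'}$, and let $m$ be the supremum of the dimensions of the $\lie t'$-weight spaces of $L^{\lie n'}$.
Below, lengths are taken over $\lie g'$.

\begin{lemma}\label{lem:reduce}
One has $\Len L_\chi\asymp\dim L_\chi^{\lie n'}$, $\MM(V)\asymp m$ and $\Len(V|_{\lie g'})\asymp n$.
\end{lemma}

\begin{proof}
Let $X$ be a finitely generated $\lie g'$-submodule of $L_\chi$; it lies in the category $\mathcal O$.
Left exactness gives $\dim X^{\lie n'}\le\Len X$.
The dual of $X$ in $\mathcal O$ is generated over $\UU(\bar{\lie n}')$ by $\dim X^{\lie n'}$ weight vectors.
Adding these one at a time, higher weights first, gives a filtration by highest weight modules.
The lengths of the Verma modules of $\lie g'$ are bounded (for instance by \cite[Theorem 11]{So90}), so $\Len X\lesssim\dim X^{\lie n'}$.
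This proves the first claim.

By Fact \ref{fact:PI},
\[
\PIdeg\mathcal A\le\MM(L)\le\sup_\chi\Len L_\chi\lesssim\PIdeg\mathcal A\asymp\MM(V).
\]
The weights of $L_\chi^{\lie n'}$ lie in one shifted orbit of the Weyl group of $G'$.
Hence $\sup_\chi\Len L_\chi\asymp m$, and the second claim follows.

The first claim also gives $\Len L\asymp n$.
If $\dim\mathcal A=\infty$, then $\Len L$ and $\Len V$ are both infinite.
Otherwise $\mathcal A$ is the product of its primary components $\mathcal A_\chi$.
Let $D_\chi$ be the largest dimension of an irreducible $\mathcal A_\chi$-module.
Both $V_\chi$ and $L_\chi$ are faithful over $\mathcal A_\chi$, so every irreducible $\mathcal A_\chi$-module occurs in each.
By Fact \ref{fact:PI}, their lengths lie between $D_\chi$ and $CD_\chi$.
Summing over $\chi$ gives $\Len V\asymp\Len L$.
\end{proof}

\subsection{Proof of the main theorem}

Let $v_0$ be a highest weight vector of $L$.
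Let $L_k$ be the sum of the weight spaces of weights $\lambda-\rho-\eta$ with $\hgt\eta\le k$.
It is finite dimensional and $\lie b$-stable.

\begin{lemma}\label{lem:dense}
\begin{enumerate}
\item An element $u\in\UU^{[k]}$ maps $L_{2k}$ into $L_{3k}$. If $uL_{2k}=0$, then $u\in I$.
\item Every linear endomorphism of $L_k$ is the restriction of an element of $\UU_{3k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weights of $\UU^{[k]}$ have heights in $[-k,k]$.
This gives the first sentence, and shows that $E=\ad(\UU(\bar{\lie n}))u$ is spanned by elements $\ad(y)u$ with $y$ of height at least $-2k$.
If $uL_{2k}=0$, it follows that $Ev_0=0$.
Since $E$ is $\ad\bar{\lie n}$-stable, it then kills $\UU(\bar{\lie n})v_0=L$.

As $L$ is irreducible, every linear form on $L_k$ sends $v$ to the coefficient of $v_0$ in $xv$, for some $x\in\UU(\lie n)\cap\UU_k$.
A polynomial $z$ of degree $k$ in $\rho^\vee$ projects $L_k$ onto $\CC v_0$.
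Every vector of $L_k$ is $yv_0$ with $y\in\UU_k$.
The elements $yzx$ therefore give all endomorphisms of rank one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:reduce}, we must show that $m\asymp E_c(\infty)$ and $n\asymp E_{c+r}(\infty)$.
Define $m(k)$ and $n(k)$ like $m$ and $n$, with $L_k$ in place of $L$.

\emph{Upper bounds.}
Lemma \ref{lem:dense} gives $h_{\{1\}}(k)\le(\dim L_{3k})^2$.
Hence, by Proposition \ref{prop:lower},
\begin{equation}\label{eq:L}
\dim L_k\gtrsim E_{\frac12\dim}(k).
\end{equation}
Let $v_1,\dots,v_l\in L_k^{\lie n'}$ be linearly independent, and put $v=(v_1,\dots,v_l)\in L^{\oplus l}$.
By Lemma \ref{lem:dense}, $\UU_{3k}v$ contains $L_k^{\oplus l}$.
The associated graded ideal of the annihilator of $v$ contains $\gr I+\lie n'S$.
If the $v_i$ have a common $\lie t'$-weight, it contains $\gr I+\lie b'S$.
Therefore
\[
n(k)\dim L_k\le H_{\gr I+\lie n'S}(3k),\qquad m(k)\dim L_k\le H_{\gr I+\lie b'S}(3k).
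\]
Combining this with \eqref{eq:L} and Propositions \ref{prop:upper} and \ref{prop:dim}, we get
\begin{equation}\label{eq:upper}
m(k)\lesssim E_c(k),\qquad n(k)\lesssim E_{c+r}(k).
\end{equation}
Letting $k\to\infty$ proves the upper bounds.

\emph{Lower bounds.}
If $m=\infty$, then $n=\infty$ and nothing is left to prove.
Assume $m<\infty$.
The space $\UU(\lie g_0)v_0$ lies in one $\lie t'$-weight space of $L^{\lie n'}$, so it is finite dimensional.
It generates $L$ over $\lie g_{<0}$.
Hence a vector of $\lie t'$-weight $\mu$ lies in $L_k$ once $k\ge C|\mu|+k_0$, where $k_0$ may depend on $\lambda$ but $C$ does not.

Let $\Sigma_k$ be the set of $\chi$ for which the projection of $L_{2k}$ to $L_\chi$ is non-zero.
This projection is a finite-dimensional $\lie b'$-module.
So, for $\chi\in\Sigma_k$, some weight of $L_\chi^{\lie n'}$ occurs in $L_{2k}$, and the other weights are its shifted Weyl group conjugates.
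Consequently $L_\chi^{\lie n'}\subset L_{C'k}$ for all $\chi\in\Sigma_k$, provided that $k$ is large in terms of $\lambda$.

By Lemma \ref{lem:dense}, $((\UU/I)^{[k]})^{G'}$ embeds in $\bigoplus_{\chi\in\Sigma_k}\End_{\lie g'}(L_\chi)$.
By Proposition \ref{prop:lower}, Fact \ref{fact:ham} and Lemma \ref{lem:reduce}, for large $k$ we obtain
\begin{equation}\label{eq:lower}
E_{2c+r}(k)\lesssim h_{G'}(k)\le\sum_{\chi\in\Sigma_k}(\Len L_\chi)^2\lesssim m\cdot n(C'k).
\end{equation}
Since $n(C'k)\lesssim E_{c+r}(k)$ by \eqref{eq:upper}, we get $m\gtrsim E_c(k)$ for all large $k$.
Thus $m\asymp E_c(\infty)$, and this number is finite.
Dividing \eqref{eq:lower} by it and letting $k\to\infty$ gives $n\gtrsim E_{c+r}(\infty)$.
\end{proof}

In particular, boundedness can be decided for an arbitrary family.

\begin{corollary}\label{cor:family}
The function $\MM$ is bounded on a family of irreducible $(\lie g,K)$-modules if and only if there is one $t$ such that $G'$ acts coisotropically on the orbit $\OO_t$ of every member.
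The length of the restriction is bounded if and only if there is one $t$ such that $G'$ has an open orbit in each of these $\OO_t$.
\end{corollary}

\begin{proof}
The integer $c(\OO_t)$ is bounded and non-increasing in $t$.
So $\MM(V)\gtrsim t$ if $c(\OO_t)>0$, and $\MM(V)\lesssim t^{C}$ if $c(\OO_t)=0$.
The same applies to $c+r$, which by Fact \ref{fact:ham} vanishes exactly when there is an open orbit.
\end{proof}

\section{Cohomologically induced modules}\label{sec:coh}

To deduce Theorem \ref{thm:coh}, we locate the orbits $\OO_t$ of a cohomologically induced module.

\subsection{Exponent of growth}

Let $\lie p=\lie l\oplus\lie u$ be $\theta$-stable as in the introduction, $\lie z$ the center of $\lie l$, and $K_L$ the centralizer of $\lie z$ in $K$.
We use the unnormalized functors
\[
\pro(Z)=\Hom_{\lie p}(\UU,Z)_{K_L},\qquad\Rc^j(Z)=R^j\Gamma^K_{K_L}(\pro(Z)).
\]
Identify $\lie t$ with a Cartan subalgebra of $\lie l$ by conjugation.
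If $Z$ has infinitesimal character $\lambda_Z$, then $\pro(Z_\xi)$ and $\Rc^j(Z_\xi)$ have infinitesimal character $\lambda_\xi=\lambda_Z+\xi-\rho_{\lie u}$.

\begin{fact}[{\cite[Chapter V]{KV95}, \cite[Section 6.3]{Wa88}}]\label{fact:zuck}
The functors $\Rc^j$ preserve finite length and vanish for $j>s=\dim(\lie u\cap\lie k)$.
Let $X$ be a $(\lie g,K_L)$-module and $F\subset\UU$ a finite-dimensional $G$-submodule.
Under the isomorphism $R^j\Gamma(F\otimes X)\simeq F\otimes R^j\Gamma(X)$, the action map $F\otimes X\to X$ induces the action map of $F$ on $R^j\Gamma(X)$.
In particular, $\Ann X\subset\Ann R^j\Gamma(X)$.
\end{fact}

By the Poincar\'e--Birkhoff--Witt theorem, $\Ann\pro(Z_\xi)$ is the largest two-sided ideal in $(\lie u+\Ann Z_\xi)\UU$.
So Lemma \ref{lem:ind} applies to it when $Z$ is irreducible.

\begin{lemma}\label{lem:top}
Let $Z$ be irreducible and $V$ a non-zero quotient of $\Rc^s(Z_\xi)$.
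If $k<\delta(\xi)$, then $\Ann V\cap\UU^{[k]}\subset\Ann\pro(Z_\xi)$.
\end{lemma}

\begin{proof}
Let $F\subset\UU^{[k]}$ be an irreducible $G$-submodule not annihilating $\pro(Z_\xi)$.
We show that $FV\ne0$.
Let $Q$ be the primary component of $F\otimes\pro(Z_\xi)$ for the infinitesimal character $\lambda_\xi$.
The action map is non-zero on $Q$.

The module $F\otimes\pro(Z_\xi)\simeq\pro(F\otimes Z_\xi)$ is filtered with quotients $\pro(F'\otimes Z_\xi)$, where $F'$ runs over the $\lie z$-weight spaces of $F$.
The infinitesimal characters in such a quotient have the form $\lambda_\xi+\eta$, with $\eta$ a weight of $F'$.
Suppose that $\lambda_\xi+\eta=y\lambda_\xi$ for a Weyl group element $y$.
Then $y$ lies in the integral Weyl group, since $\eta$ is in the root lattice.
Write $\lambda_\xi=w\Lambda$ as in Section \ref{sec:prim}.
As $w^{-1}\eta=w^{-1}yw\Lambda-\Lambda$ is a weight of $F$, \eqref{eq:far} gives $w^{-1}yw\in W_k$.
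So $\eta$ is in the span of the roots of $\lie l_k(\lambda_\xi)$, and $\lie l_k(\lambda_\xi)\subset\lie l$ because $k<\delta(\xi)$.
Thus only $F'=F^{\lie z}$ contributes, and $Q\simeq\pro(Z')$ for a direct summand $Z'$ of $F^{\lie z}\otimes Z_\xi$.

The center $\lie z$ acts on $Z'$ and $Z_\xi$ by the same character, and the corresponding weight space of $\pro(Z')$ is $Z'$.
By Frobenius reciprocity, the map $Q\to\pro(Z_\xi)$ is $\pro(\phi)$ for some $\phi\colon Z'\to Z_\xi$.
Being non-zero, $\phi$ is onto.
Since $\Rc^{s+1}=0$, the map $\Rc^s(\phi)$ is onto as well.
By Fact \ref{fact:zuck}, $F\Rc^s(Z_\xi)=\Rc^s(Z_\xi)$, and hence $FV=V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coh}]
Let $I=\Ann V$ and let $\OO_t$ be the orbits attached to $V$.
We use only Theorem \ref{thm:main} and the monotonicity of $c$, so the argument applies equally to lengths and $c+r$.

1. If $t<\delta(\xi)$, then $\lie l_t$ is conjugate to a Levi subalgebra of $\lie l$.
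So $\overline{\OO_t}$ contains the closure of $\Ind_{\lie l_t}^{\lie g}\{0\}$, and hence the Richardson orbit $\Ind_{\lie l}^{\lie g}\{0\}$.
By Fact \ref{fact:ham}, $c(\OO_t)\ge c(G/P)$ on $[1,\delta(\xi))$.

2. We have $\UU_k\subset\UU^{[Ck]}$.
By Lemmas \ref{lem:top} and \ref{lem:ind}, the homogeneous elements of $\gr I$ of degree less than $\delta(\xi)/C$ vanish on $\OO$.
By Proposition \ref{prop:nilp}, each member of a fixed homogeneous generating set of $\II(\OO_t)$ has a power of degree $\lesssim t$ in $\gr I$.
Hence $\OO\subset\overline{\OO_t}$, and so $c(\OO_t)\ge c(\OO)$, for $t<\delta(\xi)/C'$.

3. By Fact \ref{fact:zuck} and Lemma \ref{lem:ind}, $\gr I$ contains a power of $\II(\OO)$ whose exponent depends only on $Z$.
By Corollary \ref{cor:recog}, $c(\OO_t)\le c(\OO)$ for $t\ge C_Z$.
This settles the case $c(\OO)=0$.
In general, $\OO_t=\OO(V)$ for $t\ge C_Z(1+|\xi|)$.
If $\MM(V)<\infty$, then $c(\OO_t)=0$ in this range, and the bound follows.
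\end{proof}

\subsection{Sphericity and boundedness}

\begin{corollary}\label{cor:coh}
Let $Z$ be irreducible, $\OO=\Ind_{\lie l}^{\lie g}\OO(Z)$, and $\{\xi_i\}$ a family of characters with $\sup_i\delta(\xi_i)=\infty$.
\begin{enumerate}
\item Let $V_i$ be an irreducible subquotient of $\Rc^{j_i}(Z_{\xi_i})$.
If $\MM(V_i)$ is bounded, then $G/P$ is $G'$-spherical.
If $\Len(V_i|_{\lie g'})$ is bounded, then $G'$ is transitive on $G/P$.
\item Let $V_i$ be an irreducible quotient of $\Rc^s(Z_{\xi_i})$.
Then $\MM(V_i)$ is bounded if and only if $G'$ acts coisotropically on $\OO$, and $\Len(V_i|_{\lie g'})$ is bounded if and only if $G'$ has an open orbit in $\OO$.
\end{enumerate}
\end{corollary}

\begin{proof}
This follows from Theorem \ref{thm:coh}.
For transitivity, use that $G'$ is transitive on $G/P$ exactly when it has an open orbit in the Richardson orbit \cite[Lemma 4.6]{Ki25}.
\end{proof}

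\begin{remark}
To recover Fact \ref{fact:source}, take an irreducible quotient of each $\Rc^j(Z_\xi)$.
It is a subquotient of $\Rc^j(Z'_\xi)$ for a composition factor $Z'$ of $Z$, and one $Z'$ serves for a Zariski dense set of $\xi$.
On that set $\delta$ is unbounded, since $\{\xi:\delta(\xi)\le t\}$ lies in finitely many hyperplanes.

Our hypothesis is weaker than Zariski density: it holds along any ray not parallel to a wall.
It cannot be replaced by $\sup_i|\xi_i|=\infty$.
For example, the $\lie{sl}_3$-modules of highest weight $b\varpi_1+\varpi_2$ have weight multiplicities at most $2$, although the full flag variety is not spherical for the torus.
\end{remark}

\end{document}
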